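\documentclass[10pt,a4paper]{article}
\usepackage[centertags]{amsmath}
\usepackage{amsfonts,amssymb,amsthm}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\PM}{\mathcal{P}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\Act}{\mathcal{A}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\s}{\mathsf{s}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{\mathrm{d}}

\title{On the growth of Schubert polynomials and a class of transport problems with concave mobility}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

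\begin{abstract}
We study the value $\Upsilon_w$ at $(1,\dots,1)$ of the Schubert polynomial of a large permutation $w\in S_n$.
We prove that $n^{-2}\log\Upsilon_w$ converges whenever $w$ converges to a permuton.
The limit is continuous in the permuton and is given by a transport problem for densities in $[0,1]$,
whose unknown is a field of concave mobility functions.
In particular $n^{-2}\log_2\max_w\Upsilon_w$ has a limit, which answers a question of Stanley.
Finally, we examine the formula on two explicit flows and deduce that this limit is larger than $0.296$.
Hence layered permutations, whose growth rate is $0.2932\ldots$, are not asymptotically optimal.
\end{abstract}

\section{Introduction}

In \cite{St17}, Stanley considers the principal specializations of the Schubert polynomials and their maximum,
$$\Upsilon_w:=\mathfrak S_w(1,\dots,1),\qquad u(n):=\max_{w\in S_n}\Upsilon_w .$$
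He shows that the limit points of $n^{-2}\log_2u(n)$ lie in $[1/4,1/2]$, and he asks whether
\begin{equation}\label{eq:stanley}
\lim_{n\to\infty}\frac{\log_2 u(n)}{n^2}
\end{equation}
exists, what its value is, and which permutations realize it.
The positive integer $\Upsilon_w$ counts the reduced pipe dreams of $w$.
We shall use it only through Macdonald's identity \cite{Mac,FS}
\begin{equation}\label{eq:mac}
\Upsilon_w=\frac1{\ell!}\sum_{(i_1,\dots,i_\ell)\in R(w)}i_1i_2\cdots i_\ell ,
\end{equation}
where $\ell=\ell(w)$ is the number of inversions of $w$ and $R(w)$ is the set of its reduced words.

In \cite{MPP}, Morales, Pak and Panova solve the problem for \emph{layered} permutations,
the direct sums of decreasing permutations, for which there is a product formula.
The limit \eqref{eq:stanley}, restricted to this class, exists and equals $0.2932\ldots$.
Merzon and Smirnov \cite{MS} had conjectured that $u(n)$ is always attained by a layered permutation.
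Anderson, Panova and Petrov \cite{APP} found a counterexample by computer,
but their data suggested that the layered value is still the correct growth rate.
The upper bound $0.377\ldots$ comes from the enumeration of alternating sign matrices.
The analogous question for Grothendieck polynomials is solved in \cite{MPPY} with integrable methods.
To our knowledge, the existence of \eqref{eq:stanley} has remained open and the lower bound of \cite{MPP} has not been improved.

Our approach comes from transport theory.
Extending \cite{DNS}, Lisini and Marigonda \cite{LM} connect densities with values in a bounded interval by solutions of
\begin{equation}\label{eq:CE}
\partial_t\rho+\partial_x\nu=0,
\end{equation}
and they measure the flux by the action $\int|\nu|^p/h(\rho)^{p-1}$.
The \emph{mobility} $h$ is concave, and it may vanish at both ends of the interval.
Concavity makes the problem convex in $(\rho,\nu)$, and two consequences are exploited in \cite{LM}.
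A solution can be mollified without increasing its action.
It can also be moved away from the saturation values, where $h$ degenerates,
by a convex combination with a density lying strictly inside the interval.

We now explain how this idea applies to \eqref{eq:mac}.
Let a word act on a row of particles and holes, the letter $i$ moving a particle from $i$ to $i+1$ when this is possible.
The word contains a reduced word of $w$ exactly when, for every $k$,
it carries the particles initially in $\{1,\dots,k\}$ at least as far as $w$ does.
On a large scale each of these $n$ evolutions is a solution of \eqref{eq:CE} with $0\le\rho\le1$.
The pairs $(\rho,\nu)$ that a small piece of the word can sustain form a convex set, which we describe by
\begin{equation}\label{eq:constraint}
|\nu|\le h(\rho)
\end{equation}
for a concave $h$. This is the case $p=\infty$ of the action of \cite{LM}, but now the mobility is the unknown.
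A random word produces a given mobility $h$ at an exponential cost $I(h)$ per unit area,
and we minimize the total cost among the fields of mobilities that transport $w$.
The two operations taken from \cite{LM} turn an arbitrary field into one that can be realized by a word.
Mollification makes the evolutions smooth.
The convex combination gives them a finite speed of propagation, so that pieces of words can be placed side by side.

Several other ingredients have a history.
The action of words on particles is the one used in \cite{AHR,MPPY}.
Cutting a configuration into nearly affine pieces and reassembling copies of them is the method of \cite{CKP} for tilings
and of \cite{BGS,Ver} for upper tails in first passage percolation.
Deviations of order $n^2$ for a single exclusion process are studied in \cite{OT}.
Our numerical bound also relies on Stanley's enumeration of sorting networks \cite{St84}
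and on Dauvergne's theorem on their limit shape \cite{Dau}.

The principal results are the following; the precise statements are in Sections \ref{sec:var} and \ref{sec:large}.
\begin{itemize}
\item There is a continuous function $S$ on the space of permutons such that
$n^{-2}\log\Upsilon_{w_n}\to S(\gamma)$ whenever $w_n\in S_n$ converges to $\gamma$.
It is given by a variational formula over fields of concave mobilities.
\item The limit \eqref{eq:stanley} exists and equals $\max S/\log2$.
The asymptotically extremal permutations are those approaching the set of maximizers of $S$.
\item An analogous formula gives the number of reduced words of $w_n$ up to a factor $e^{o(n^2)}$, for every limit permuton.
\item The limit \eqref{eq:stanley} is larger than $0.296$.
Thus, for large $n$, every layered $w\in S_n$ satisfies $\Upsilon_w\le2^{-0.002\,n^2}u(n)$.
\end{itemize}
We do not compute $\max S$ in closed form, and we do not identify the maximizers explicitly.

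\section{Preliminaries}

\subsection{Notation}

The product of a word $(i_1,\dots,i_\ell)$ is obtained from $12\cdots n$
by exchanging successively the entries in positions $i_j$ and $i_j+1$.
The reverse permutation is $w_0$. For $w\in S_n$ and $0\le i,k\le n$ we set
$$\K^k_w(i):=\#\{p>i:\ w(p)\le k\}.$$

A \emph{permuton} is a probability measure on $[0,1]^2$ with uniform marginals.
The set $\PM$ of permutons is compact for the weak topology.
To $w\in S_n$ we associate the permuton $\gamma_w$ with density $n$ on the squares
$(\frac{p-1}n,\frac pn]\times(\frac{w(p)-1}n,\frac{w(p)}n]$, and $w_n\to\gamma$ means $\gamma_{w_n}\to\gamma$.
Every permuton is the limit of a sequence $w_n\in S_n$, $n\in\N$ (see \cite{HKMRS}). We put
$$K^y_\gamma(x):=\gamma\big((x,1]\times[0,y]\big),\qquad
\inv(\gamma):=(\gamma\otimes\gamma)\{x<x',\ y>y'\}.$$
If $w_n\to\gamma$, then $n^{-1}\K^k_{w_n}(i)-K_\gamma^{k/n}(i/n)\to0$ uniformly and $\ell(w_n)/n^2\to\inv(\gamma)$.

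A \emph{weight} is a function $a:(0,1]\to(0,\infty)$ which, for some $N$, is constant on each interval $(\frac{l-1}N,\frac lN]$.
We define
$$Z_a(w):=\frac{n^\ell}{\ell!}\sum_{(i_1,\dots,i_\ell)\in R(w)}\ \prod_{j=1}^\ell a(i_j/n),\qquad \ell=\ell(w).$$
Note that $Z_{\lambda a}(w)=\lambda^{\ell}Z_a(w)$, and that $Z_a(w)\ge(\min a)^\ell\,\Upsilon_w\ge(\min a)^\ell$ by \eqref{eq:mac}.

\begin{lemma}\label{lem:weight}
Let $a_N(x):=\lceil Nx\rceil/N$. For every $w\in S_n$,
$$0\le\log Z_{a_N}(w)-\log\Upsilon_w\le n^2\int_0^1\log\Big(1+\frac1{Nx}\Big)\d x .$$
\end{lemma}
\begin{proof}
We use the known fact (cf.\ \cite{AG}) that a reduced word has at most $kn$ letters $\le k$.
Indeed, each letter moves an entry $v$ to the right, past a larger entry.
The number of larger entries on the left of $v$ then grows by one, it never decreases,
and it is smaller than the position of $v$.
So $v$ moves to the right from a position $\le k$ at most $k$ times.

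By summation by parts, $\sum_jf(i_j)\le n\sum_{k=1}^nf(k)$ for every non-increasing $f\ge0$.
Since $x\le a_N(x)\le x+1/N$, it suffices to take $f(k)=\log(1+n/(Nk))$ and to use \eqref{eq:mac}.
\end{proof}

\subsection{Diagrams and height functions}

A \emph{diagram} is a finite set $D$ of points $(i,t)\in\Z\times\R$, called \emph{crosses}, with distinct times $t$.
We call $i$ the \emph{column} of the cross. Reading the columns in order of time gives a word.
Given $n$ and a weight $a$, let $\PP_a$ be the law of the Poisson diagram in $\{1,\dots,n-1\}\times[0,1]$
with rate $n\,a(i/n)$ in column $i$.
An event is \emph{increasing} if it is preserved when crosses are added.
Increasing events are positively correlated, by the Harris inequality \cite[Chapter 20]{LP}.
We also recall that a Poisson variable $N$ with mean at most $v$ satisfies
\begin{equation}\label{eq:chernoff}
\PP(N\ge F)\le\exp\big(-F\log(F/v)+F\big)\qquad\forall\,F>0 .
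\end{equation}

\begin{definition}[Height functions]
Let $J\subset\Z$ be an interval with at least two points.
A function $H:J\times[t_0,t_1]\to\R$ is a \emph{height function} for $D$ if
\begin{enumerate}
\item[(H1)] $0\le H(i-1,t)-H(i,t)\le1$;
\item[(H2)] $H(i,\cdot)$ is a non-decreasing right-continuous step function, which jumps only at the crosses of column $i$.
\end{enumerate}
\end{definition}
Height functions form a convex set, stable under minima and under addition of constants.
They remain height functions when crosses are added. By (H1), their jumps are at most $1$.

For a diagram with columns in $\{1,\dots,n-1\}$ and $0\le k\le n$, the \emph{exclusion height} $\K^k(i,t)$, $0\le i\le n$,
starts from $\K^k(i,0)=(k-i)_+$ and is updated at each cross $(i,t)$ by
\begin{equation}\label{eq:update}
\K^k(i,t):=\min\{\K^k(i-1,t),\ \K^k(i+1,t)+1\}.
\end{equation}
It is a height function, with $\K^k(0,t)=k$ and $\K^k(n,t)=0$.
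Recall that the \emph{Demazure product} of a word is computed like its product,
but skipping the exchanges that would remove an inversion.
One checks letter by letter that $\K^k(\cdot,t)=\K^k_v$, where $v$ is the Demazure product of the letters up to time $t$.
In particular $0\le\K^{k+1}-\K^k\le1$.
We denote by $K_n^y(x,t)$ the bilinear interpolation in $(x,y)\in[0,1]^2$ of $n^{-1}\K^{ny}(nx,t)$.

\begin{lemma}[Comparison]\label{lem:comp}
Let $H$ be a height function on $J\times[t_0,t_1]$.
If $H\le\K^k$ at time $t_0$, and at all times on the two extreme columns of $J$, then $H\le\K^k$ on $J\times[t_0,t_1]$.
\end{lemma}
\begin{proof}
At a cross $(i,t)$ of an interior column, the values in the columns $i\pm1$ do not change,
and $H(i,t)\le\min\{H(i-1,t),H(i+1,t)+1\}$ by (H1). We conclude by \eqref{eq:update} and induction.
\end{proof}

In particular the exclusion heights increase when crosses are added.

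\begin{lemma}[Subwords]\label{lem:sub}
For $w\in S_n$ let $A_w$ be the event that, at the final time, $\K^k(i,\cdot)\ge\K^k_w(i)$ for all $i,k$. Then
$$\exp\Big(-n\sum_{i=1}^{n-1}a(i/n)\Big)Z_a(w)\le\PP_a(A_w)\le Z_a(w).$$
\end{lemma}
\begin{proof}
By \cite[Theorem 2.1.5]{BB}, $A_w$ holds if and only if the Demazure product is $\ge w$ in the Bruhat order.
By \cite[Lemma 3.4]{KM}, this happens if and only if the word of $D$ has a subword in $R(w)$.
The left-hand side is the probability that the whole word belongs to $R(w)$.
The right-hand side is the expected number of subsets of $D$ whose word belongs to $R(w)$.
\end{proof}

The next lemma will remove small errors at the end of our construction.

\begin{lemma}[Sweeps]\label{lem:sweep}
Let $a$ be a weight and $\theta>0$. There is $p=p(a,\theta)>0$ such that, for $1\le j\le n$,
the Poisson diagram with rates $na(i/n)$ on the time interval $(1,1+\theta]$ has, with probability at least $p^{2jn}$,
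the following property: whatever the diagram before time $1$,
$$\K^k(i,1+\theta)\ge\min\{\K^k(i,1)+j,\ k,\ n-i\}\qquad\forall\,i,k .$$
\end{lemma}
\begin{proof}
Extend $\K=\K^k$ by $\K(i)=k$ for $i\le0$ and $\K(i)=n-i$ for $i\ge n$.
By \eqref{eq:update}, the word $(1,2,\dots,n-1)$ changes $\K(i)$ into $\min\{k,\K(i+1)+1\}$,
and the word $(n-1,\dots,2,1)$ changes it into $\min\{\K(i-1),n-i\}$.
Hence $j$ words of the first kind followed by $j$ words of the second kind produce $\min\{\K(i)+j,k,n-i\}$.

Divide $(1,1+\theta]$ into $6n$ equal slots.
Put the letter $i$ of the $l$-th word of the first kind in the slot $i+2l$,
and the letter $n-i$ of the $l$-th word of the second kind in the slot $3n+i+2l$.
This respects the order of any two letters that are equal or adjacent, so it does not change the result.
The prescribed column contains a cross in the prescribed slot with probability at least $p:=1-e^{-\theta\min a/6}$,
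independently for the $2j(n-1)$ letters. Further crosses only increase the heights.
\end{proof}

\subsection{Action function}

We denote by $\CC$ the set of \emph{mobilities}, that is, of continuous concave functions $h:[0,1]\to[0,\infty)$.
We endow it with the locally uniform convergence in $(0,1)$.
For a finite set $P\subset[0,1]\times\R$, let $h_P$ be the least mobility such that $u\le h_P(\rho)$ for all $(\rho,u)\in P$.

A diagram \emph{carries} the pair $(\rho,u)$ \emph{with error} $e$ on a rectangle if it has there a height function with
$$|H(i,t)+\rho\,i-u\,t|\le e .$$
The pairs $(\rho,0)$ are always carried, and the pairs carried with a given error form a convex set. Therefore
\begin{equation}\label{eq:hull}
\begin{gathered}
\text{if all the points of $P$ are carried with error $e$,}\\
\text{then so is every $(\rho,u)$ with $0\le u\le h_P(\rho)$.}
\end{gathered}
\end{equation}

\begin{definition}[Action of a mobility]\label{def:I}
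For $h\in\CC$ and $\delta\in(0,1/2)$, let $G_\delta(h;m,\tau)$ be the increasing event that, on $\{1,\dots,m\}\times[0,\tau]$,
every pair $(\rho,h(\rho))$ with $\rho\in[\delta,1-\delta]$ is carried with error $\delta\tau$.
If $\PP$ is the law of the Poisson diagram with rate $1$, we set
$$I_\delta(h):=\inf\Big\{-\frac{\log\PP\big(G_\delta(h;m,\tau)\big)}{m\tau}:\ \tau\ge\frac1\delta,\ m\ge\frac\tau\delta\Big\},
\qquad I(h):=\lim_{\delta\downarrow0}I_\delta(h).$$
\end{definition}
The limit exists in $[0,\infty]$, because $I_\delta(h)$ increases as $\delta$ decreases.

\begin{proposition}[Properties of $I$]\label{prop:I}
The following hold.
\begin{enumerate}
\item $I$ is non-decreasing and lower semicontinuous on $\CC$.
\item $I(h)\ge u\log u-u$, where $u=\max h$.
\item If $h(\rho)\le L\min\{\rho,1-\rho\}$, then $I(h)\le\frac L2\log(1+L)$.
\item For $h$ as in 3, the function $b-bI(h/b)$ is a convex function of $\log b$, for $b>0$.
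\end{enumerate}
\end{proposition}
\begin{proof}
1. If $h'\le h+\delta$ on $[\delta,1-\delta]$, then $G_\delta(h;m,\tau)\subset G_{2\delta}(h';m,\tau)$ by \eqref{eq:hull}.
So $I_{2\delta}(h')\le I_\delta(h)\le I(h)$, which gives both assertions.

2. Let $\rho\in[\delta,1-\delta]$. On $G_\delta(h;m,\tau)$ every column contains at least $(h(\rho)-2\delta)\tau$ crosses.
Apply \eqref{eq:chernoff} to their total number, and let $\delta\downarrow0$.

3. Let $L>0$ and $\tau\in\frac2L\N$.
Suppose that column $i$ has a cross in the slot $(\frac{l-1}L,\frac lL]$ whenever $i+l$ is even.
This has probability $(1-e^{-1/L})^{m\tau L/2}\ge(1+L)^{-m\tau L/2}$.
Start from $H(i,0)=-\lceil i/2\rceil$, and raise $H(i,\cdot)$ by one at the first cross of each of these slots.
We obtain a height function, which shows that $(1/2,L/2)$ is carried with error $2$.
We conclude by \eqref{eq:hull}, taking $\tau$ large.

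4. Let $I^b_\delta(h)$ be defined like $I_\delta(h)$, with rate $b$ instead of $1$.
With $C:=\max\{b,1/b\}$, the time change $t\mapsto bt$ gives
$bI_{C\delta}(h/b)\le I^b_\delta(h)\le bI_{\delta/C}(h/b)$ for small $\delta$.
Hence $bI(h/b)=\lim_{\delta\downarrow0}I^b_\delta(h)$.
The probability of $G_\delta(h;m,\tau)$ at rate $b$, multiplied by $e^{bm\tau}$,
is a power series in $b$ with non-negative coefficients. Its logarithm is thus convex in $\log b$.
Convexity is preserved by the supremum over $(m,\tau)$ and by the limit in $\delta$.
\end{proof}

The following proposition shows that a mobility can be produced on large rectangles at the cost $I$,
provided that the density stays away from $0$ and $1$.

\begin{proposition}[Propagation]\label{prop:propagation}
Let $g\in\CC$ with $I(g)<\infty$, and let $M>\max g$, $\eta\in(0,1/2)$, $\zeta>0$.
If $T$ and the interval $J$ are large enough, there is an increasing event, depending on the crosses in $J\times[0,T]$,
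whose probability at rate $1$ is at least $\exp\big(-(I(g)+\zeta)|J|T\big)$ and on which the following holds.
Let $\K$ be an exclusion height, $\rho\in[\eta,1-\eta]$, $c\in\R$, and $J_0:=\{i:|i-i_0|\le2MT/\eta\}\subset J$. Then
$$\K(i,0)\ge c-\rho(i-i_0)\ \text{ on }J_0\qquad\Longrightarrow\qquad\K(i_0,T)\ge c+(g(\rho)-\zeta)T .$$
\end{proposition}
Here $0$ stands for an arbitrary initial time.
\begin{proof}
Fix a small $\delta\le\eta$, and choose $m,\tau$ as in Definition \ref{def:I} with
$\PP(G_\delta(g;m,\tau))\ge e^{-(I(g)+\delta)m\tau}$.
Put $r:=\lceil M\tau/\eta\rceil$. For small $\delta$ we have $r\le2M\tau/\eta$ and $2r/m\le4M\delta/\eta<1$.

We cover $J$ by at most $|J|/(m-2r)+1$ overlapping intervals of $m$ columns, contained in $J$,
so that every interval of $2r+1$ columns of $J$ lies in one of them.
Our event is that the translate of $G_\delta(g;m,\tau)$ occurs on each of these intervals,
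in each of the $\lfloor T/\tau\rfloor$ consecutive time slabs of length $\tau$.
By the Harris inequality it has the required probability, if $\delta$ is small and $J$ is large.

Let $u:=g(\rho)$. Consider a slab, say $[0,\tau]$, and suppose that
$\K(i,0)\ge c'-\rho(i-i_1)$ on an interval $\{|i-i_1|\le r\}\subset J$. We claim that
\begin{equation}\label{eq:slab}
\K(i_1,\tau)\ge v:=c'+(u-2\delta)\tau .
\end{equation}
On this interval there is a height function $H$ with
$$-2\delta\tau\le H(i,t)-\big(c'-\rho(i-i_1)+ut\big)\le0 .$$
The function $\tilde H(i,t):=\min\{H(i,t),\,v-(i-i_1)_+\}$ is also a height function, and $\tilde H\le\K$ at time $0$.
Since $u\tau\le\eta r$, we have $v\le c'+\rho r$ and $v-r\le c'-\rho r$.
Hence $\tilde H(i,t)\le\K(i,0)\le\K(i,t)$ for $i=i_1\pm r$ and all $t$.
Lemma \ref{lem:comp} gives $\K(i_1,\tau)\ge\tilde H(i_1,\tau)=v$, which is \eqref{eq:slab}.

By \eqref{eq:slab}, in each slab the affine lower bound rises by $(u-2\delta)\tau$,
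and the interval on which it holds loses $r$ columns on each side.
As $r\lfloor T/\tau\rfloor\le2MT/\eta$, we obtain $\K(i_0,T)\ge c+(u-2\delta)\tau\lfloor T/\tau\rfloor$.
This is sufficient if $2\delta<\zeta$ and $T$ is large.
\end{proof}

\subsection{Continuity equation and action functional}

We write $z=(x,t)\in[0,1]^2$. Solutions of \eqref{eq:CE} with $0\le\rho\le1$ and no flux at $x=0,1$
are described by their potentials $K(x,t)=\int_x^1\rho(x',t)\,\d x'$.

\begin{definition}[Solutions]
A \emph{solution of mass} $y$ is a continuous function $K\in W^{1,1}((0,1)^2)$, defined on $[0,1]^2$, such that
$K(0,t)=y$, $K(1,t)=0$ and $\rho:=-\partial_xK\in[0,1]$ a.e. Its \emph{flux} is $\nu:=\partial_tK$.
\end{definition}

\begin{definition}[Action functional]
A \emph{field} is a measurable map $z\mapsto h_z\in\CC$ on $[0,1]^2$.
It \emph{transports} $\gamma\in\PM$ if, for every rational $y\in[0,1]$, there is a solution $K^y$ of mass $y$ with
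$$K^y(x,0)=(y-x)_+,\qquad K^y(x,1)=K^y_\gamma(x),\qquad|\nu^y(z)|\le h_z(\rho^y(z))\quad\text{a.e.}$$
For a weight $a$ we set
$$\Act_a(h):=\int_{[0,1]^2}a(x)\,I\Big(\frac{h_z}{a(x)}\Big)\d z,\qquad
\II_a(\gamma):=\inf\{\Act_a(h):\ h\text{ transports }\gamma\}.$$
\end{definition}

\section{The variational formula}\label{sec:var}

We first extract a field from any family of diagrams which is not too unlikely.
Then we construct diagrams from a field, and finally we compare the two bounds.

\begin{proposition}[Compactness]\label{prop:compact}
Let $a$ be a weight and let $E_n$ be events with $\limsup_nn^{-2}\log\PP_a(E_n)=-c>-\infty$.
There exist a continuous function $K^y(x,t)$ on $[0,1]^3$ and a field $h$ such that
\begin{enumerate}
\item $K$ is the uniform limit of the functions $K_{n_j}$ of some diagrams $D_j\in E_{n_j}$, with $n_j\to\infty$;
\item for rational $y$, $K^y$ is a solution of mass $y$ and $0\le\nu^y(z)\le h_z(\rho^y(z))$ a.e.;
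\item $\Act_a(h)\le c$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1: choice of $K$.}
The functions $K_n$ take values in $[0,1]$. They are $1$-Lipschitz in $x$ and in $y$,
non-increasing in $x$ and non-decreasing in $t$.
Restricted to rational times, the functions with these properties form a compact metrizable space
for the uniform convergence at each rational time.
This space contains a point $K$ such that
\begin{equation}\label{eq:star}
\limsup_{n\to\infty}n^{-2}\log\PP_a\big(E_n\cap\{K_n\in O\}\big)\ge-c\qquad\text{for every neighbourhood $O$ of $K$.}
\end{equation}
Otherwise a finite covering would contradict the definition of $c$.

\emph{Step 2: absolute continuity in time.}
Fix $y$. Let $B$ be a finite union of disjoint rectangles $J_l\times(s_l,t_l]$ with rational times, and let
$$F:=\sum_l\int_{J_l}\big(K^y(x,t_l)-K^y(x,s_l)\big)\d x .$$
A cross raises one value of an exclusion height by at most $1$.
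So, if $F'<F$, $n$ is large and $K_n$ is close to $K$, then $B$ contains at least $F'n^2$ crosses
(with the columns rescaled by $1/n$). From \eqref{eq:star} and \eqref{eq:chernoff} we get
$$F\log\frac F{|B|\max a}-F\le c .$$
Hence $F\to0$ as $|B|\to0$, uniformly in $y$.
Taking $B=[0,1]\times(s,t]$ and using the Lipschitz bounds, we see that $K$ extends to a continuous function on $[0,1]^3$.
Taking general $B$, we see that the non-negative measure $\partial_tK^y$ is absolutely continuous.
Thus $K^y$ is a solution of mass $y$, with $\nu^y\ge0$.
Since $K$ is continuous and the $K_n$ are monotone in time,
\eqref{eq:star} also holds for the neighbourhoods of $K$ in the uniform norm of $[0,1]^3$. This proves 1.

\emph{Step 3: finitely many masses.}
A function in $W^{1,1}$ is differentiable in the $L^1$ sense at almost every point (see \cite[Section 6.1]{EG}).
The blow-ups of $K^y$ are monotone in each variable, so their convergence to the tangent plane is locally uniform.
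Hence $K^y$ is differentiable a.e.
For a finite set $Y$ of rationals, let $h^Y_z:=h_P$ with $P=\{(\rho^y(z),\nu^y(z)):y\in Y\}$. We claim that
\begin{equation}\label{eq:finite}
\Act_a(h^Y)\le c .
\end{equation}
Fix $\delta$ and an integer $L\ge2\max a/\delta$.
For $q\in\N$, divide $[0,1]^2$ into rectangles $R$ of width $1/q$ and duration $1/(qL)$.
Let $B_R$ be the event that, for every $y\in Y$, there is a height function on the columns and times of $R$
which is within $n/q^2$ of $nK^y(i/n,t)$.
The events $B_R$ are independent, and they all hold if $n$ is large and $K_n$ is uniformly close to $K$.
Define
$$f_q(z):=\liminf_{n\to\infty}\frac{-\log\PP_a(B_R)}{n^2|R|}\qquad\text{for }z\in R .$$
By \eqref{eq:star} we have $\int f_q\le c$.

Let $z=(x,t)$ be a point at which all the $K^y$, $y\in Y$, are differentiable, with $a$ constant near $x$.
Let $q$ be large and $z\in R$. On $R$ each $K^y$ is within $o(1/q)$ of its tangent plane at $z$.
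Multiplying time by $na(x)$, we turn $R$ into a rectangle with rate $1$,
with $m\sim n/q$ columns and duration $\tau=na(x)/(qL)\le\delta m$.
On $B_R$, the pairs $(\rho^y(z),\nu^y(z)/a(x))$ are carried with error $n\,o(1/q)\le\delta\tau$.
By \eqref{eq:hull}, $B_R$ is contained in a translate of $G_\delta(h^Y_z/a(x);m,\tau)$. Therefore
$$f^{(\delta)}(z):=\liminf_{q\to\infty}f_q(z)\ge a(x)\,I_\delta\big(h^Y_z/a(x)\big)\qquad\text{a.e.}$$
Two applications of Fatou's lemma, as $q\to\infty$ and along a sequence $\delta\downarrow0$, give \eqref{eq:finite}.

\emph{Step 4: conclusion.}
Let $Y$ increase to the set of all rationals in $[0,1]$. The mobilities $h^Y_z$ increase.
They stay bounded for a.e.\ $z$, by \eqref{eq:finite} and point 2 of Proposition \ref{prop:I}.
Let $h_z$ be the continuous extension of their limit in $(0,1)$.
Then 2 holds, and 3 follows from the lower semicontinuity of $I$ and Fatou's lemma.
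\end{proof}

The first step of the next proof uses the two devices of \cite{LM} recalled in the Introduction.

\begin{proposition}[Construction of diagrams]\label{prop:construct}
Let $a$ be a weight, $\theta>0$, and $w_n\in S_n$ with $w_n\to\gamma$. Then
$$\liminf_{n\to\infty}n^{-2}\log\PP_{(1+\theta)a}(A_{w_n})\ge-\II_a(\gamma).$$
\end{proposition}
\begin{proof}
By a time change, we may work with the rates $na(i/n)$ on the time interval $[0,1+\theta]$.
Let $h$ transport $\gamma$, with $\Act_a(h)<\infty$, and let $K^y$ be the corresponding solutions.
Fix a small $\eta$ with $1/\eta\in\N$, and let $Y:=\{0,\eta,2\eta,\dots,1\}$.

\emph{Step 1: regularization.}
We extend $K^y$ to $\R^2$ by composing it with the projection onto $[0,1]^2$.
Then $\rho^y\in[0,1]$ everywhere and $\nu^y=0$ outside the square.
For a standard mollifier $k_\eps$ we set
$$\tilde K^y:=(1-2\eta)\,K^y*k_\eps+\eta(1-x),\qquad
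\tilde\rho^y:=-\partial_x\tilde K^y\in[\eta,1-\eta],\qquad\tilde\nu^y:=\partial_t\tilde K^y .$$
For small $\eps$ we have $|\tilde K^y-K^y|\le3\eta$ on $[0,1]^2$ for all $y\in Y$.
Let $g_z:=h_P$ with $P=\{(\tilde\rho^y(z),\tilde\nu^y(z)-\eta):y\in Y\}$.

As $\eps\downarrow0$, for a.e.\ $z$ the pair $(\tilde\rho^y,\tilde\nu^y)$ converges to $((1-2\eta)\rho^y+\eta,(1-2\eta)\nu^y)$.
Since $h_z$ is concave and non-negative,
$$(1-2\eta)\nu^y\le(1-2\eta)h_z(\rho^y)\le h_z\big((1-2\eta)\rho^y+2\eta\cdot\tfrac12\big).$$
Hence, for a.e.\ $z$, we have $g_z\le h_z$ as soon as $\eps$ is small enough.

Let $W:=\sum_{y\in Y}|\nu^y|$ and $\Theta(u):=u\log(1+u)$.
By point 2 of Proposition \ref{prop:I}, $\Theta(W)$ is integrable. Moreover
$$g_z(\rho)\le\eta^{-1}(W*k_\eps)(z)\,\min\{\rho,1-\rho\}.$$
By point 3 of Proposition \ref{prop:I} and Jensen's inequality, $aI(g_z/a)\le C\,\Theta(W)*k_\eps$,
with $C$ independent of $\eps$. The right-hand side converges in $L^1$.
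Fatou's lemma and the monotonicity of $I$ then give $\limsup_{\eps\downarrow0}\Act_a(g)\le\Act_a(h)$.
We fix $\eps$ such that
$$\Act_a(g)\le\Act_a(h)+\eta .$$
Now the functions $\tilde K^y$ are smooth.
The mobilities $g_z$ are bounded by a constant smaller than some $M$, they are uniformly Lipschitz,
and they depend continuously on $z$ in the uniform norm. Their actions are bounded.

\emph{Step 2: choice of the event.}
Divide $[0,1]^2$ into cells $Q$ of width $1/q$ and duration $\Delta:=1/q^2$.
We keep only the cells which meet $\{2\eta\le x\le1-2\eta\}$.
Let $Q^+$ be the cell $Q$ widened by $3M\Delta/\eta$ on each side, and let $b_Q$ be the minimum of $a$ on $Q^+$.
In each cell choose a point at which $b_QI(g_z/b_Q)$ is within $\eta$ of its infimum over $Q$,
and call $g_Q$ the mobility at this point.
As $q\to\infty$, we have $|Q^+|/|Q|\to1$, and the cells for which $a$ is not constant on $Q^+$ have vanishing total area.
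So, for $q$ large, $|g_Q-g_z|\le\eta$ for all $z\in Q$, and
$$\sum_Q|Q^+|\,\big(b_QI(g_Q/b_Q)+\eta\big)\le\Act_a(h)+4\eta .$$
In each $Q^+$ we multiply time by $nb_Q$, so that all the rates are at least $1$.
We apply Proposition \ref{prop:propagation} with the mobility $g_Q/b_Q$, the bound $M/b_Q$, $T=nb_Q\Delta$ and $\zeta=\eta/\max a$.
Let $E$ be the intersection of the resulting events. By the Harris inequality,
\begin{equation}\label{eq:PE}
\liminf_{n\to\infty}n^{-2}\log\PP_a(E)\ge-\Act_a(h)-4\eta .
\end{equation}

\emph{Step 3: the heights on $E$.}
Fix $y\in Y$, and write $\K:=\K^{\lfloor ny\rfloor}$ and $t_l:=l\Delta$.
We claim that, if $q$ is large and then $n$ is large, on $E$ we have
\begin{equation}\label{eq:induction}
n^{-1}\K(i,t_l)\ge\tilde K^y(i/n,t_l)-e_l,\qquad e_l:=6\eta+4\eta t_l,\qquad0\le i\le n .
\end{equation}
This is clear for $l=0$.
It also holds at all times if $i/n$ is within $2\eta$ of $0$ or of $1$.
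Indeed, in that case $|n^{-1}\K-K^y|\le2\eta+1/n$, by the boundary values and the bounds on the slopes.

Assume \eqref{eq:induction} for $l$, and let $x=i_0/n\in[2\eta,1-2\eta]$.
Let $Q$ be a cell of the $l$-th slab containing $z=(x,t_l)$.
By Taylor's formula, for $|i-i_0|\le2Mn\Delta/\eta$,
$$n^{-1}\K(i,t_l)\ge\tilde K^y(z)-\tilde\rho^y(z)\frac{i-i_0}n-e_l-C\Delta^2,$$
where $C$ does not depend on $q$ and $n$.
We have $\tilde\rho^y(z)\in[\eta,1-\eta]$ and $g_Q(\tilde\rho^y(z))\ge\tilde\nu^y(z)-2\eta$.
So Proposition \ref{prop:propagation} yields
$$n^{-1}\K(i_0,t_{l+1})\ge\tilde K^y(z)+\big(\tilde\nu^y(z)-3\eta\big)\Delta-e_l-C\Delta^2
\ge\tilde K^y(x,t_{l+1})-e_l-3\eta\Delta-2C\Delta^2 .$$
If $2C\Delta\le\eta$, this is \eqref{eq:induction} for $l+1$.

\emph{Step 4: conclusion.}
At time $1$ we have found $n^{-1}\K^{\lfloor ny\rfloor}(i,1)\ge K^y_\gamma(i/n)-13\eta$ for $y\in Y$.
Both $\K^k$ and $\K^k_{w_n}$ are non-decreasing and $1$-Lipschitz in $k$. Hence, on $E$ and for large $n$,
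$$\K^k(i,1)\ge\K^k_{w_n}(i)-15\eta n\qquad\forall\,i,k .$$
Since $\K^k_{w_n}(i)\le\min\{k,n-i\}$, the event $A_{w_n}$ holds at time $1+\theta$
if, in addition, the independent event of Lemma \ref{lem:sweep} occurs with $j=\lceil15\eta n\rceil$.
By \eqref{eq:PE}, the lower limit in the statement is at least
$$-\Act_a(h)-4\eta-30\eta\log(1/p).$$
Here $p=p(a,\theta)$ does not depend on $\eta$. We let $\eta\downarrow0$ and take the infimum over $h$.
\end{proof}

\begin{theorem}[Weighted reduced words]\label{th:weighted}
For every weight $a$ and every $\gamma\in\PM$ there is $S_a(\gamma)\in\R$ such that
$n^{-2}\log Z_a(w_n)\to S_a(\gamma)$ whenever $w_n\in S_n$ and $w_n\to\gamma$. For every $\eps>0$,
\begin{equation}\label{eq:Sa}
0\le S_a(\gamma)+\II_{\eps a}(\gamma)+\inv(\gamma)\log\eps\le\eps\int_0^1a(x)\,\d x .
\end{equation}
\end{theorem}
\begin{proof}
By Lemma \ref{lem:sub} and the bound $Z_a(w)\ge(\min a)^{\ell(w)}$, the sequence $n^{-2}\log Z_a(w_n)$ is bounded,
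and Proposition \ref{prop:compact} applies to $E_n=A_{w_n}$ with the weight $\eps a$.
The resulting solutions satisfy $K^y(x,0)=(y-x)_+$ and $K^y(x,1)\ge K^y_\gamma(x)$.
The functions $\min\{K^y(x,t),K^y_\gamma(x)\}$ are solutions from $(y-x)_+$ to $K^y_\gamma$.
At almost every point, they have either the same gradient as $K^y$ or zero flux.
So the field $h$ transports $\gamma$, and
$$\limsup_{n\to\infty}n^{-2}\log\PP_{\eps a}(A_{w_n})\le-\II_{\eps a}(\gamma).$$
Using the first inequality of Lemma \ref{lem:sub} and $Z_{\eps a}=\eps^{\ell}Z_a$, we obtain
$$\limsup_{n\to\infty}n^{-2}\log Z_a(w_n)\le-\II_{\eps a}(\gamma)-\inv(\gamma)\log\eps+\eps\int_0^1a .$$
In particular $\II_{\eps a}(\gamma)<\infty$.
The second inequality of Lemma \ref{lem:sub} and Proposition \ref{prop:construct} give, for every $\theta>0$,
$$\liminf_{n\to\infty}n^{-2}\log Z_a(w_n)\ge-\II_{\eps a}(\gamma)-\inv(\gamma)\log\big((1+\theta)\eps\big).$$
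We let $\theta\downarrow0$. The two bounds depend on the sequence only through $\gamma$,
and they differ by $\eps\int_0^1a$, where $\eps$ is arbitrary.
\end{proof}

For $a\equiv1$, the theorem says that a permutation $w_n\to\gamma$ with $\ell$ inversions has
$\ell!\,n^{-\ell}\exp\big(n^2S_1(\gamma)+o(n^2)\big)$ reduced words.

\begin{theorem}[Growth of Schubert polynomials]\label{th:main}
The formula
$$S(\gamma):=\lim_{N\to\infty}\Big(\inv(\gamma)\log N-\II_{a_N/N}(\gamma)\Big),\qquad a_N(x)=\lceil Nx\rceil/N,$$
defines a continuous function on $\PM$, and
\begin{equation}\label{eq:uniform}
\lim_{n\to\infty}\ \max_{w\in S_n}\big|n^{-2}\log\Upsilon_w-S(\gamma_w)\big|=0 .
\end{equation}
In particular
$$\lim_{n\to\infty}\frac{\log u(n)}{n^2}=\max_{\gamma\in\PM}S(\gamma).$$
A sequence $w_n\in S_n$ satisfies $\Upsilon_{w_n}=u(n)e^{-o(n^2)}$ if and only if all its limit permutons are maximizers of $S$.
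\end{theorem}
\begin{proof}
By Lemma \ref{lem:weight} and Theorem \ref{th:weighted}, the functions $S_{a_N}$ converge uniformly to a function $S$,
and $n^{-2}\log\Upsilon_{w_n}\to S(\gamma)$ whenever $w_n\to\gamma$.
The formula for $S$ follows from \eqref{eq:Sa} with $\eps=1/N$.
The convergence also holds along any increasing sequence of sizes,
because such a sequence can be completed to one indexed by all $n$.

Let $\gamma_j\to\gamma$. We can choose increasing sizes $n_j$ and permutations $v_j\in S_{n_j}$ such that
$\gamma_{v_j}$ is within $1/j$ of $\gamma_j$, for a fixed metric on $\PM$, and
$|n_j^{-2}\log\Upsilon_{v_j}-S(\gamma_j)|\le1/j$.
Then $v_j\to\gamma$, and so $S(\gamma_j)\to S(\gamma)$. Thus $S$ is continuous.
If \eqref{eq:uniform} failed, the compactness of $\PM$ would give a convergent sequence of counterexamples, which is impossible.
The last two assertions follow from \eqref{eq:uniform}, since every permuton is a limit of permutations.
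\end{proof}

\section{Permutons with a large growth rate}\label{sec:large}

We do not know the function $I$ explicitly. However, Theorem \ref{th:weighted} uses the same $I$ for all permutons and all weights.
We can therefore estimate it on the reverse permutation, whose reduced words are well understood, and apply the estimate elsewhere.
Throughout this section
$$\s(\rho):=\frac{\sin\pi\rho}\pi,\qquad\kappa:=\frac4{\pi^2}.$$

\begin{definition}[Speed profiles]
A \emph{speed profile} is a function $V=\sqrt U$, where $U\in C^{1,1}([0,1])$ satisfies
$$U(0)=U(1)=0,\qquad U>0\ \text{ in }(0,1),\qquad U''\ge-2\pi^2\ \text{ a.e.}$$
We denote by $X_t$ the solution of $\ddot X=\frac12U'(X)$ whose initial datum $(X_0,\dot X_0)$ has the density
$$p(x,v):=\frac1{\pi\sqrt{U(x)-v^2}}\qquad\text{on }\{0<x<1,\ v^2<U(x)\}.$$
We denote by $\gamma_V$ the law of $(X_1,X_0)$.
\end{definition}
The flow preserves the Lebesgue measure and the quantity $U(x)-v^2$. So it is global, and $p$ is invariant.
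At every time $X_t$ is uniform on $[0,1]$, and in particular $\gamma_V$ is a permuton.
Given $X_t=x$, the velocity has the law of $V(x)\cos\alpha$, with $\alpha$ uniform on $[0,\pi]$.
For $V_0(x):=\pi\sqrt{x(1-x)}$ one finds
\begin{equation}\label{eq:arch}
X_t=\tfrac12\big(1+\xi_1\cos\pi t+\xi_2\sin\pi t\big),
\end{equation}
where $\xi$ has the density $(2\pi\sqrt{1-|\xi|^2})^{-1}$ on the unit disc.
This is the generalized flow of Brenier \cite{Bre}, and the Archimedean process of \cite{AHRV}.

\begin{lemma}\label{lem:flow}
Let $V$ be a speed profile. The field $h_z=V(x)\,\s$ transports $\gamma_V$,
by means of the solutions $K^y(x,t):=\PP(X_0\le y,\,X_t>x)$. Moreover
$$\inv(\gamma_V)\ge\kappa\int_0^1V(x)\,\d x .$$
\end{lemma}
\begin{proof}
Differentiating $\EE[\mathbf 1_{X_0\le y}\,\varphi(X_t)]$ for $\varphi\in C^1$, we see that $K^y$ is a solution with
$$\rho^y=\PP(X_0\le y\mid X_t=x),\qquad\nu^y=\EE\big[\dot X_t\mathbf 1_{X_0\le y}\mid X_t=x\big].$$
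Among the events of conditional probability $\rho$, the flux is largest for the one consisting of the largest velocities.
By symmetry,
\begin{equation}\label{eq:bathtub}
|\nu^y|\le\frac{V(x)}\pi\int_0^{\pi\rho^y}\cos\alpha\,\d\alpha=V(x)\,\s(\rho^y).
\end{equation}
This proves the first assertion.

Let $X'$ be an independent copy of $X$.
The difference $f=X-X'$ satisfies $\ddot f=k(t)f$ with $k\ge-\pi^2$.
If it vanishes at two times $s<t$, then $\int_s^t\dot f^2\le\pi^2\int_s^tf^2$,
and Wirtinger's inequality gives $t-s\ge1$ unless $f\equiv0$.
At a fixed time $f\ne0$ almost surely. So, almost surely, $f$ has at most one zero in $[0,1]$.
Dividing $[0,1]$ into $N$ equal intervals and using stationarity, we get
$$\inv(\gamma_V)=\PP(X_0<X_0',\,X_1>X_1')=N\,\PP\big(X_0<X'_0,\ X_{1/N}>X'_{1/N}\big).$$
The accelerations are bounded, so the last event contains
$\{0<N(X_0'-X_0)<\dot X_0-\dot X_0'-C/N\}$.
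We change variables by $x'=x+r/N$. Since $p$, extended by zero, is lower semicontinuous, Fatou's lemma gives
$$\inv(\gamma_V)\ge\iiint p(x,v)\,p(x,v')\,(v-v')_+\,\d v\,\d v'\,\d x
=\frac12\,\EE|\cos\alpha-\cos\alpha'|\int_0^1V .$$
Here $\alpha,\alpha'$ are independent and uniform, and $\EE|\cos\alpha-\cos\alpha'|=8/\pi^2$.
\end{proof}

\subsection{The case of the reverse permutation}

We use two known results.
\begin{enumerate}
\item[(R1)] \cite{St84}: $w_0\in S_n$ has $\binom n2!\big/\prod_{k=1}^{n-1}(2k-1)^{n-k}$ reduced words.
\item[(R2)] \cite{Dau}: let $v_{n,t}$ be the product of the first $\lfloor t\binom n2\rfloor$ letters
of a uniformly random reduced word of $w_0\in S_n$.
For every $t\in[0,1]$, $\gamma_{v_{n,t}}$ converges in probability to the law of $(X_t,X_0)$, with $X$ given by \eqref{eq:arch}.
\end{enumerate}
For $b>0$ we define
$$\psi(b):=b-b\,I(\s/b)-\kappa\log b .$$
Equivalently, for $b,V>0$,
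\begin{equation}\label{eq:psi}
b\,I(V\s/b)=b-V\psi(b/V)-\kappa V\log(b/V).
\end{equation}

\begin{proposition}\label{prop:psi}
The function $\psi$ is bounded from below, and
$$\lim_{b\downarrow0}\psi(b)\ge\psi_*:=\kappa\Big(2+\log\frac\pi8\Big).$$
\end{proposition}
\begin{proof}
Since $\s(\rho)\le\min\{\rho,1-\rho\}$, Proposition \ref{prop:I} shows that $\psi$ is a convex function of $\log b$, and that
\begin{equation}\label{eq:psibounds}
b-\kappa\log b-\tfrac12\log(1+1/b)\le\psi(b)\le b-\kappa\log b .
\end{equation}
In particular $\psi$ is continuous, and it has a limit $\psi_0\in[-\infty,+\infty]$ as $b\downarrow0$.

Fix $\eps>0$ and consider the constant weight $\eps$.
Conditionally on the word of the diagram being in $R(w_0)$, this word is uniform,
and the times are an independent ordered sample of $\binom n2$ uniform variables.
By (R2) and the monotonicity in time, $K_n$ then converges uniformly, in probability,
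to the function $K$ of Lemma \ref{lem:flow} for $V_0$.
Let $E_n$ be the event that the word is in $R(w_0)$ and $\|K_n-K\|_\infty\le\delta_n$, where $\delta_n\to0$ slowly enough.
Then $\PP_\eps(E_n)=(1-o(1))\,e^{-\eps n(n-1)}\eps^{\binom n2}Z_1(w_0)$. By (R1),
$$\lim_{n\to\infty}n^{-2}\log Z_1(w_0)=-\int_0^1(1-r)\log(2r)\,\d r=\tfrac34-\tfrac12\log2 .$$
Proposition \ref{prop:compact} gives a field $h$ such that $\nu^y\le h_z(\rho^y)$ a.e.,
for these solutions $K^y$ and all rational $y$, and
$$\Act_\eps(h)\le\eps-\tfrac12\log\eps-\tfrac34+\tfrac12\log2 .$$
By \eqref{eq:arch}, $X_0-\frac12=(X_t-\frac12)\cos\pi t-\pi^{-1}\dot X_t\sin\pi t$.
Hence, for $0<t<1$ and given $X_t=x$, the event $\{X_0\le y\}$ consists of the velocities above a threshold.
So equality holds in \eqref{eq:bathtub}, with $\nu^y\ge0$, and $\rho^y$ runs continuously from $0$ to $1$ as $y$ does.
It follows that $h_z\ge V_0(x)\,\s$ a.e.

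We now use the monotonicity of $I$, formula \eqref{eq:psi}, and the values
$$\int_0^1V_0=\frac{\pi^2}8=\frac1{2\kappa},\qquad\int_0^1V_0\log V_0=\frac1{2\kappa}\Big(\frac12+\log\frac\pi4\Big).$$
The terms $\eps$ and $\frac12\log\eps$ cancel, and we are left with
\begin{equation}\label{eq:average}
\int_0^1V_0\,\psi(\eps/V_0)\,\d x\ge1+\frac12\log\frac\pi8=\psi_*\int_0^1V_0\,\d x\qquad\forall\,\eps>0 .
\end{equation}
Suppose that $\psi_0<c'<\psi_*$. By \eqref{eq:psibounds} there is $C$ such that $\psi(b)\le c'+Cb$ for all $b>0$.
The left-hand side of \eqref{eq:average} is then at most $c'\int_0^1V_0+C\eps$, a contradiction for small $\eps$.
Thus $\psi_0\ge\psi_*$. Together with \eqref{eq:psibounds}, this also shows that $\psi$ is bounded from below.
\end{proof}

\subsection{The case of a general speed profile}

\begin{theorem}\label{th:profile}
For every speed profile $V$,
$$S(\gamma_V)\ge\mathcal E(V):=\frac4{\pi^2}\int_0^1V(x)\Big(2+\log\frac{\pi x}{8V(x)}\Big)\d x .$$
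\end{theorem}
\begin{proof}
Let $a=a_N$ and $\eps\in(0,1)$. By \eqref{eq:Sa}, Lemma \ref{lem:flow} and \eqref{eq:psi},
\begin{align*}
S_a(\gamma_V)&\ge-\int_0^1\eps a\,I\Big(\frac{V\s}{\eps a}\Big)\d x-\inv(\gamma_V)\log\eps\\
&=\int_0^1\Big(V\psi\Big(\frac{\eps a}V\Big)+\kappa V\log\frac aV-\eps a\Big)\d x
+\Big(\inv(\gamma_V)-\kappa\int_0^1V\Big)\log\frac1\eps .
\end{align*}
The last term is non-negative, by Lemma \ref{lem:flow}.
Letting $\eps\downarrow0$, we obtain from Proposition \ref{prop:psi} and Fatou's lemma
$$S_a(\gamma_V)\ge\int_0^1V\Big(\psi_*+\kappa\log\frac aV\Big)\d x\ge\mathcal E(V),$$
because $a_N(x)\ge x$. Finally, $S_{a_N}\to S$ as $N\to\infty$.
\end{proof}

The integrand of $\mathcal E$ is largest when $V$ is a fixed multiple of $x$.
We therefore take $V$ linear, and bend it down to $V(1)=0$ as quickly as the condition $U''\ge-2\pi^2$ allows.
The resulting profile has no zeros inside $(0,1)$.
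This is where it differs from a layered permutation, for which no flux crosses the boundary between two layers.

\begin{theorem}[Layered permutations are not optimal]\label{th:bound}
We have
$$\lim_{n\to\infty}\frac{\log_2u(n)}{n^2}>0.296 .$$
\end{theorem}
\begin{proof}
Define
\begin{equation}\label{eq:U}
U(x):=\begin{cases}\pi^2x^2/8&\text{if }0\le x\le2/3,\\[2pt]
\pi^2(x-\frac12)(1-x)&\text{if }2/3\le x\le1.\end{cases}
\end{equation}
At $x=2/3$ both expressions have the value $\pi^2/18$ and the derivative $\pi^2/6$.
Their second derivatives are $\pi^2/4$ and $-2\pi^2$. So $V=\sqrt U$ is a speed profile.
By Theorems \ref{th:main} and \ref{th:profile} and Lemma \ref{lemma:integral} below,
$$\lim_{n\to\infty}n^{-2}\log u(n)\ge\mathcal E(V)>0.2052>0.296\,\log2 .\qedhere$$
\end{proof}

Since the growth rate of layered permutations is smaller than $0.2933$ by \cite{MPP},
this proves the last assertion made in the Introduction.

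\subsubsection{Appendix: evaluation of the integral}

\begin{lemma}\label{lemma:integral}
For the profile defined by \eqref{eq:U} we have $\mathcal E(V)>0.2052$.
\end{lemma}
\begin{proof}
Write $V=\pi x\,r/\sqrt8$ and $A:=2-\frac32\log2>0.9602$. Then
$$\mathcal E(V)=\frac{\sqrt2}\pi\int_0^1x\,r\,(A-\log r)\,\d x .$$
On $[0,2/3]$ we have $r=1$.
On $[2/3,1]$ the substitution $v=3-2/x$ gives $r=\sqrt{1-v^2}$ and $x\,\d x=\frac4{27}(1-v/3)^{-3}\d v$.
Expanding $(1-v/3)^{-3}$ in powers of $v$, we find
$$\mathcal E(V)=\frac{\sqrt2}\pi\Big(\frac29A+\frac4{27}\sum_{k\ge0}T_k\Big),\qquad
T_k:=\binom{k+2}2\,3^{-k}M_k\Big(A+\frac{d_k}2\Big)>0,$$
where
$$M_k:=\int_0^1v^k\sqrt{1-v^2}\,\d v,\qquad M_kd_k:=-\int_0^1v^k\sqrt{1-v^2}\,\log(1-v^2)\,\d v .$$
These are a Beta integral and its derivative with respect to the exponent of $1-v^2$. Thus
$$M_0=\frac\pi4,\quad M_1=\frac13,\quad M_{k+2}=\frac{k+1}{k+4}M_k;\qquad
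d_0=2\log2-1,\quad d_1=\frac23,\quad d_{k+2}=d_k+\frac2{k+4}.$$
Rounding down, we obtain the following values.
\begin{center}
\begin{tabular}{c|ccccccc}
$k$&0&1&2&3&4&5&6\\ \hline
$T_k>$&0.9058&0.4312&0.1837&0.0737&0.0285&0.0107&0.0039
\end{tabular}
\end{center}
Their sum is $1.6375$. Since $\sqrt2/\pi>0.4501$, we conclude that
$$\mathcal E(V)>0.4501\Big(\frac29\cdot0.9602+\frac4{27}\cdot1.6375\Big)>0.2052 .\qedhere$$
\end{proof}

\end{document}
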